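\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand\e{\varepsilon}
\renewcommand\l{\lambda}
\renewcommand\L{\Lambda}
\newcommand{\R}{{\mathbb{R}}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sech}{sech}

\title{Kissing numbers and transference theorems\\ from an optimal tail bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a version of Banaszczyk's tail bound for lattices in which the critical radius $\sqrt{n/(2\pi)}$ of the Gaussian is replaced by $\sqrt n/\pi$. It gives the bound $(1/\pi^2+o(1))n$ in the Euclidean transference theorems, for the covering radius and for every pair of successive minima. We also show that no test function gives a smaller constant for the covering radius. Together these results settle, to leading order, a question of Miller and Stephens-Davidowitz. The same tail bound shows that the Euclidean kissing number of a lattice is at most $(2e/\pi)^{n/2+o(n)}$. Finally, we show that as $p\to0$ the largest possible number of nearly shortest lattice vectors in the $\ell_p$ norm is $(1/p)^{\Theta(n)}$, where the earlier upper bound was $e^{O(n/p)}$.
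\end{abstract}

\section{Introduction}

Let $\L\subset\R^n$ be a lattice of covolume $|\L|$, and let $\L^*$ be its dual. We write
\[
\sigma_p(\L) \ := \ \min_{\l\in\L_{\ne0}}\|\l\|_p
\qquad\text{and}\qquad
\rho_p(\L) \ := \ \max_{v\in\R^n}\min_{\l\in\L}\|\l-v\|_p
\]
for the minimal length and the covering radius in the $\ell_p$ norm. The $i$-th successive minimum $\sigma_2^{(i)}(\L)$ is the least radius of a Euclidean ball about the origin that contains $i$ linearly independent lattice vectors. A \emph{transference theorem} bounds the product of one of these lengths for $\L$ with another for $\L^*$.

The best such bounds in the Euclidean norm come from Banaszczyk's tail bound \cite{Banaszczyk}. It says that the sum of $e^{-\pi\|x\|_2^2}$ over the points $x\in\L+v$ with $\|x\|_2\ge(1+\eta)\sqrt{n/(2\pi)}$ is an exponentially small fraction of the sum over all of $\L$. Banaszczyk deduced that $\sigma_2^{(i)}(\L)\,\sigma_2^{(n+1-i)}(\L^*)\le n$, and his argument also gives
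\begin{equation}\label{eq:ban}
\sigma_2(\L)\,\rho_2(\L^*) \ \ \le \ \ \Big(\frac1{2\pi}+o(1)\Big)n \ \ \approx \ \ 0.1592\,n\,.
\end{equation}
Aggarwal and Stephens-Davidowitz \cite{AS} lowered this constant to $0.1275$ by combining the Gaussian with the Kabatiansky--Levenshtein bound \cite{KL}.

\subsection{A tail bound inside the Gaussian radius}

Miller and Stephens-Davidowitz \cite{MS} showed that Banaszczyk's argument applies to any sufficiently regular positive function whose Fourier transform is non-negative and decreases along rays. They used this to bound kissing numbers in $\ell_p$ norms and to prove a transference theorem in the $\ell_1$ norm. They also asked whether optimized test functions can improve \eqref{eq:ban}, and gave heuristic evidence that positive mixtures of Gaussians cannot \cite[Section 3.1]{MS}.

We answer this question and find the best constant that test functions can give. In Theorem~\ref{thm:function} we construct a radial function $f=\widehat f$ that is positive and decreasing, and whose mass lies inside the radius $R=(1/\pi+\eta)\sqrt n$. Here $\eta>0$ is any small constant and $n$ is large. The function is a \emph{signed} mixture of Gaussians. For some $\delta=\delta(\eta)>0$ it satisfies
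\begin{flalign}
\text{(\textbf{Corollary~\ref{cor:tail}}:)}&&
\sum_{\substack{\l\in\L\\ \|\l+v\|_2\ge tR}}f(\l+v) \ \ \le \ \ 2t^{-\delta n}\sum_{\l\in\L}f(\l)&&
\end{flalign}
for every lattice $\L$, every $v\in\R^n$, and every $t\ge1$.

The construction builds on the recent determination by OpenAI \cite[Chapter 1]{OpenAI} of the exponential rate of the Cohn--Elkies sphere packing bound \cite{CE}, where the radius $\sqrt n/\pi$ first appeared. From that work we take the idea of multiplying the Mellin transform of a Gaussian by a symmetric factor, the weight in \eqref{eq:w}, and the use of the saddle point method. Our appendix adapts its maximum principle argument. The functions in \cite{OpenAI} are designed to meet sign conditions, whereas we also need monotonicity, convexity, and two-sided control of the tail. We obtain these by averaging over dilations, which attaches a power-law tail and confines the saddle point analysis to a ball. We prove everything that we need about these functions, and do not use the theorems of \cite{OpenAI}.

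\subsection{Applications}

Our main application is the pair of transference bounds
\begin{flalign}\label{eq:introtransf}
\text{(\textbf{Theorem~\ref{thm:transference}}:)}&&
\begin{aligned}
\sigma_2(\L)\,\rho_2(\L^*) \ \ &\le \ \ (1/\pi^2+o(1))\,n\,,\\
\sigma_2^{(i)}(\L)\,\sigma_2^{(n+1-i)}(\L^*) \ \ &\le \ \ (1/\pi^2+o(1))\,n\,,
\end{aligned}&&
\end{flalign}
where $1/\pi^2\approx0.1013$. By the Cauchy--Schwarz inequality, the first of these also replaces the constant $0.154264$ in the $\ell_1$ transference theorem of \cite{MS} by $1/\pi^2$. In Theorem~\ref{thm:optimal} we prove that $1/\pi^2$ is the exact limit of the method for the Euclidean covering radius. This holds for a class of arguments that contains the one in \cite{MS} and assumes no monotonicity.

The tail bound also controls the number of short vectors. For all $u\ge1$,
\begin{flalign}
\text{(\textbf{Theorem~\ref{thm:kissing}}:)}&&
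\#\{\l\in\L:\|\l\|_2\le u\,\sigma_2(\L)\} \ \ \le \ \ \big((\sqrt{2e/\pi}+o(1))\,u\big)^n.&&
\end{flalign}
In particular, the lattice kissing number is at most $2^{(\kappa+o(1))n}$ with $\kappa=\frac12\log_2(2e/\pi)\approx0.3956$. The best earlier bounds that we know are those for arbitrary kissing configurations. Their exponents are about $0.401$ in \cite{KL} and about $0.3966$ in \cite[Chapter 2]{OpenAI}.

Lastly, we return to the bound of \cite{MS} on the same count in the $\ell_p$ norm, which is roughly $e^{u^pn/p}$. Theorem~\ref{thm:smallp} replaces it by $(Cu/p)^n$ for $p\le1$, and gives lattices for which the count is at least $(c\sqrt{(\log u)/p}\,)^{n-1}$. For fixed $u>1$, the base of the exponential therefore grows polynomially in $1/p$.

We do not determine the true transference constants. The Conway--Thompson lattices \cite[Chapter II]{MH} show only that they are at least $1/(2\pi e)\approx0.0585$. Nor do we decide whether Euclidean lattice kissing numbers can be exponentially large; see \cite{LK,BHLS} for lower bounds of the form $e^{c\sqrt n}$.

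\section{The test function and its tail bound}

We write $\widehat F(y)=\int_{\R^n}F(x)e^{-2\pi ix\cdot y}dx$, and $V_n$ for the volume of the Euclidean unit ball. If $F$ and $\widehat F$ are continuous and $O((1+\|x\|_2)^{-n-1})$, then the Poisson summation formula
\begin{equation}\label{eq:psf}
\sum_{\l\in\L}F(\l+v) \ \ = \ \ \frac1{|\L|}\sum_{y\in\L^*}\widehat F(y)\,e^{2\pi iy\cdot v}
\end{equation}
holds \cite[Chapter VII]{SW}.

\begin{thm}[The test function]\label{thm:function}
For every $\eta\in(0,\frac14)$ there is a $\delta\in(0,\eta)$ with the following property. Let $n$ be sufficiently large, and put
\[
R \ := \ (1/\pi+\eta)\sqrt n\qquad\text{and}\qquad m \ := \ (1+\delta)n\,.
\]
Then there is a function $\phi\in C^2([0,\infty))$ with $\phi(0)=1$ such that the following hold.
\begin{enumerate}
\item\label{it:dual} The function $f(x):=\phi(\|x\|_2^2)$ on $\R^n$ satisfies $\widehat f=f$.
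\item\label{it:signs} We have $\phi>0$, $\phi'<0$, and $\phi''>0$ on $(0,\infty)$.
\item\label{it:tail} There is a number $A\ge(\sqrt n/4)^{\delta n}/V_n$ such that, for $j=0,1,2$,
\[
\phi^{(j)}(z) \ \ = \ \ (1+o(1))\,\frac{d^j}{dz^j}\big(Az^{-m/2}\big)
\]
as $n\to\infty$, uniformly for $z\ge R^2$.
\end{enumerate}
\end{thm}

The tail bound follows by the argument of \cite{Banaszczyk,MS}.

\begin{cor}[Tail bound]\label{cor:tail}
For large $n$, every lattice $\L\subset\R^n$, every $v\in\R^n$, and every $t\ge1$,
\begin{equation}\label{eq:tail}
\sum_{\l\in\L}f(\l+v) \ \le \ \sum_{\l\in\L}f(\l)
\qquad\text{and}\qquad
\sum_{\substack{\l\in\L\\ \|\l+v\|_2\ge tR}}f(\l+v) \ \le \ 2t^{-\delta n}\sum_{\l\in\L}f(\l)\,.
\end{equation}
\end{cor}

\begin{proof}
Since $f=\widehat f$ is positive and radially decreasing, two uses of \eqref{eq:psf} give
\[
\sum_{\l\in\L}f\Big(\frac{\l+v}t\Big) \ \le \ \frac{t^n}{|\L|}\sum_{y\in\L^*}f(ty) \ \le \ \frac{t^n}{|\L|}\sum_{y\in\L^*}f(y) \ = \ t^n\sum_{\l\in\L}f(\l)\,.
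\]
The case $t=1$ is the first claim. The second follows because $f(x/t)\ge\frac12t^mf(x)$ for $\|x\|_2\ge tR$, by Part~\ref{it:tail}.
\end{proof}

The rest of this section proves Theorem~\ref{thm:function}. The constant $1/\pi$ comes from the integral
\begin{equation}\label{eq:wallis}
\int_0^\infty e^{-2b}\tanh b\,\frac{db}b \ \ = \ \ \sum_{j\ge1}(-1)^{j-1}\log\frac{j+1}j \ \ = \ \ \log\frac\pi2\,.
\end{equation}
To see this, expand $e^{-2b}\tanh b=\sum_{j\ge1}(-1)^{j-1}(e^{-2jb}-e^{-2(j+1)b})$, integrate termwise, and use Wallis's product.

For $0<\e<\eta$, put $\delta:=\e^2/16$ and
\begin{equation}\label{eq:w}
w(b) \ := \ (1-\e)\,\frac{e^{-2b}}{2b^2\cosh b}\,\mathbf 1_{[\e,1/\e]}(b)\,,\qquad
h(u) \ := \ \int_0^\infty w(b)(\cosh ub-1)\,db\,.
\end{equation}
The function $h$ is even and entire, and is convex on $\R$. It and its derivatives are bounded on each vertical strip. By \eqref{eq:wallis}, $2h'(1)$ increases to $\log(\pi/2)$ as $\e\to0$. We fix $\e$ so small that
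\begin{equation}\label{eq:choice}
\frac{1+2\delta}{2\pi}\,e^{-2h'(1)} \ \ \le \ \ (1/\pi+\eta)^2.
\end{equation}
In this section, $c$, $C$, and implied constants are positive and depend only on $\e$.

We first build a self-dual function $g$ that has the right signs on a ball. Let
\[
H(s) \ := \ \exp\Big(-\frac n2\,h\Big(\frac{2s}n-1\Big)\Big).
\]
Let $\omega$ be the sum of the images of the measure $\frac n4w(b)\,db$ under the two maps $b\mapsto\pm2b/n$, and let $\mu:=e^{\omega(\R)}\sum_{k\ge0}(-\omega)^{*k}/k!$. Then $\mu$ is an even signed measure on $\R$, all exponential moments of $|\mu|$ are finite, and $\int e^{(n/2-s)t}d\mu(t)=H(s)$. Define
\[
\gamma(z) \ := \ \int_\R e^{nt/2}\exp(-\pi e^{2t}z)\,d\mu(t)\quad(z\ge0)\,,\qquad g(x) \ := \ \gamma(\|x\|_2^2)\,.
\]
All derivatives of $\gamma$ are bounded and rapidly decreasing. The Fourier transform exchanges the Gaussians indexed by $t$ and $-t$, so $\widehat g=g$.

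For $j=0,1,2$ and $r>0$, put $g_j(r):=(-2r^2)^j\gamma^{(j)}(r^2)$. For $\Re s>0$, direct integration gives
\begin{equation}\label{eq:mellin}
\int_0^\infty g_j(r)\,r^{s-1}dr \ = \ P_j(s)M(s)\,,\qquad M(s) \ := \ \tfrac12\pi^{-s/2}\,\Gamma(s/2)\,H(s)\,,
\end{equation}
where $P_0=1$, $P_1=s$, and $P_2=s(s+2)$. Since $H$ is bounded on vertical strips, Mellin inversion gives
\begin{equation}\label{eq:inversion}
g_j(r) \ \ = \ \ \frac1{2\pi}\int_\R P_j(a+i\tau)\,M(a+i\tau)\,r^{-a-i\tau}\,d\tau\qquad(a>0)\,.
\end{equation}
The factor $|H|$ is smallest on the real axis. The weight $w$ is chosen so that the decay of the gamma function just compensates for this, on all vertical lines up to
\[
a_1 \ := \ (1+2\delta)n\,.
\]

\begin{lem}\label{lem:damping}
For $0<a\le a_1$ and $\tau\in\R$,
\[
|M(a+i\tau)| \ \ \le \ \ M(a)\,\exp\Big(-\frac\e{12}\min\{\tau^2/a,\,|\tau|\}\Big).
\]
\end{lem}

\begin{proof}
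Put $u:=2a/n-1\in(-1,1+4\delta]$ and $\zeta:=2\tau/n$, and let
\[
J \ := \ \int_0^\infty(1-\cos\tau t)\,\frac{e^{-at}}{2t^2}\,dt \ = \ \frac n2\int_0^\infty(1-\cos\zeta b)\,\frac{e^{-(1+u)b}}{2b^2}\,db\,.
\]
Malmst\'en's integral for $\log\Gamma$ and the inequality $1-e^{-2t}\le2t$ give
\[
\log\Big|\frac{\Gamma((a+i\tau)/2)}{\Gamma(a/2)}\Big| \ = \ -\int_0^\infty(1-\cos\tau t)\,\frac{e^{-at}}{t(1-e^{-2t})}\,dt \ \le \ -J\,.
\]
From the definition of $H$,
\begin{equation}\label{eq:Hgrowth}
\log\Big|\frac{H(a+i\tau)}{H(a)}\Big| \ = \ \frac n2\int_0^\infty(1-\cos\zeta b)\,w(b)\cosh(ub)\,db\,.
\end{equation}
For $0<b\le1/\e$, the quantity $e^{(u-1)b}\cosh(ub)/\cosh b$ is at most $1$ if $|u|\le1$. If $1\le u\le1+4\delta$, it is at most $e^{2(u-1)b}\le e^{\e/2}$. As $(1-\e)e^{\e/2}\le1-\e/2$, we find that
\[
w(b)\cosh(ub) \ \le \ (1-\e/2)\,\frac{e^{-(1+u)b}}{2b^2}\,.
\]
Thus \eqref{eq:Hgrowth} is at most $(1-\e/2)J$, and $|M(a+i\tau)|\le M(a)e^{-\e J/2}$. Finally, differentiating in $\tau$ shows that
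\[
J \ = \ \frac12\int_0^{|\tau|}\arctan(y/a)\,dy \ \ge \ \frac16\min\{\tau^2/a,\,|\tau|\}\,.\qedhere
\]
\end{proof}

Let $L:=\log M$ on $\Re s>0$, taken real on the real axis, and let $\psi:=\Gamma'/\Gamma$. Letting $\tau\to0$ in Lemma~\ref{lem:damping} gives
\begin{equation}\label{eq:convex}
L''(a) \ \ \ge \ \ \frac\e{6a}\qquad(0<a\le a_1)\,.
\end{equation}
The series $\psi'(z)=\sum_{k\ge0}(z+k)^{-2}$ and the bounds on the derivatives of $h$ give
\begin{equation}\label{eq:derivs}
L''(a) \ \le \ C/a\qquad\text{and}\qquad|L'''(a+i\tau)| \ \le \ C/a^2\qquad(1\le a\le a_1,\ \tau\in\R)\,.
\end{equation}
The point $s=a$ is a saddle point of $M(s)r^{-s}$ when $r$ equals $r(a):=e^{L'(a)}$. Explicitly,
\begin{equation}\label{eq:radius}
r(a)^2 \ \ = \ \ \pi^{-1}\exp\big(\psi(a/2)-2h'(2a/n-1)\big)\,.
\end{equation}
By \eqref{eq:convex} and \eqref{eq:radius}, the map $a\mapsto r(a)$ is an increasing bijection from $(0,a_1]$ onto $(0,R_1]$, where $R_1:=r(a_1)$. Using $\log x-1/x\le\psi(x)\le\log x$, the monotonicity of $h'$, and \eqref{eq:choice}, we obtain
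\begin{equation}\label{eq:radii}
r(a)^2 \ \le \ Ca\,,\qquad R_1 \ \le \ R\,,\qquad r(n) \ \ge \ (1/\pi-o(1))\sqrt n\,.
\end{equation}

\begin{lem}\label{lem:positive}
For large $n$, we have $g_j(r)>0$ for $j=0,1,2$ and all $0<r\le R_1$.
\end{lem}

\begin{proof}
If not, there are a fixed $j$, a sequence $n\to\infty$, and radii $r=r_n\in(0,R_1]$ with $g_j(r)\le0$. After passing to a subsequence, either $r\to\infty$ or $r$ is bounded.

Suppose that $r\to\infty$. Write $r=r(a)$, so that $a\to\infty$ by \eqref{eq:radii}. Substituting $\tau=y/\sqrt{L''(a)}$ in \eqref{eq:inversion} shows that $g_j(r)$ is a positive multiple of
\begin{equation}\label{eq:saddle}
\int_\R\frac{P_j(a+i\tau)}{P_j(a)}\,\exp\big(L(a+i\tau)-L(a)-i\tau L'(a)\big)\,dy\,.
\end{equation}
By \eqref{eq:convex} and \eqref{eq:derivs}, $|\tau|$ is within a constant factor of $|y|\sqrt a$, and the exponent is $-y^2/2+O(|y|^3/\sqrt a)$. Hence the integrand tends pointwise to $e^{-y^2/2}$. By Lemma~\ref{lem:damping}, its absolute value is at most $C(1+|y|)^2e^{-c\min\{y^2,|y|\}}$. So \eqref{eq:saddle} tends to $\sqrt{2\pi}>0$, which is a contradiction.

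Now suppose that $r$ is bounded. We have $P_j(s)\Gamma(s/2)=2^j\Gamma(s/2+j)$. Moving the contour in \eqref{eq:inversion} to $\Re s=-2j-1$ crosses only the pole at $s=-2j$, and gives
\begin{multline}\label{eq:smallr}
\frac{g_j(r)}{r^{2j}H(0)} \ \ = \ \ (2\pi)^j\,\frac{H(-2j)}{H(0)}\\
+ \ \frac{2^{j-1}}{2\pi i}\int_{\Re s=-2j-1}\pi^{-s/2}\,\Gamma(s/2+j)\,\frac{H(s)}{H(0)}\,r^{-s-2j}\,ds\,.
\end{multline}
For fixed $s$ we have $H(s)/H(0)\to q^{-s/2}$ as $n\to\infty$, where $q:=e^{-2h'(1)}$. Formula \eqref{eq:Hgrowth} holds for every real $a$, and $w(b)\cosh(ub)\le(1-\e)/(2b^2)$ when $|u|\le3$. Also $\int_0^\infty(1-\cos\zeta b)\,b^{-2}db=\pi|\zeta|/2$. Therefore, on the line $s=-2j-1+i\tau$,
\[
|H(s)/H(0)| \ \le \ Ce^{(1-\e)\pi|\tau|/4},\qquad|\Gamma(s/2+j)| \ \le \ Ce^{-\pi|\tau|/4},\qquad|r^{-s-2j}| \ = \ r\,.
\]
By dominated convergence, \eqref{eq:smallr} converges, uniformly for bounded $r$, to the same expression with $q^{-s/2}$ in place of $H(s)/H(0)$. This is the expression that one obtains from $\gamma(z)=e^{-\pi qz}$, so it equals $(2\pi q)^je^{-\pi qr^2}$. The limit is bounded below by a positive constant for bounded $r$, which is again a contradiction.
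\end{proof}

We have no information about the sign of $g_j$ beyond $R_1$. However, that region contributes very little to the integral \eqref{eq:mellin} at $s=m$.

\begin{lem}\label{lem:error}
For $j=0,1,2$, we have $E_j:=\int_{R_1}^\infty|g_j(r)|\,r^{m-1}dr=o(M(m))$ as $n\to\infty$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:damping} and \eqref{eq:inversion} with $a=a_1$ give $|g_j(r)|\le Cn^3M(a_1)\,r^{-a_1}$. Since $a_1-m=\delta n$, it follows that $E_j\le Cn^2M(a_1)R_1^{-\delta n}$. By Taylor's theorem at $a_1$ and \eqref{eq:convex},
\[
L(m) \ \ \ge \ \ L(a_1)-\delta n\log R_1+\frac{\e(\delta n)^2}{12a_1}\,.
\]
Hence $E_j\le Cn^2e^{-cn}M(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:function}]
We average the dilates of $g$ against the kernel $K(y):=\min\{y^m,y^{-\delta n}\}$. Put
\[
\Phi(z) \ := \ \int_0^\infty\gamma(zy^2)\,K(y)\,\frac{dy}y\,,
\]
which lies in $C^2([0,\infty))$ once $\delta n>4$. Because $m>n$, the Fourier transform of $\Phi(\|x\|_2^2)$ may be taken under the integral sign. It equals
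\[
\int_0^\infty y^{-n}g(x/y)\,K(y)\,\frac{dy}y \ \ = \ \ \int_0^\infty g(xy)\,y^nK(1/y)\,\frac{dy}y\,.
\]
Since $y^nK(1/y)=K(y)$, the function $\Phi(\|x\|_2^2)$ is its own Fourier transform.

For $r>0$ and $j=0,1,2$, a change of variables gives
\[
\Phi_j(r) \ := \ (-2r^2)^j\,\Phi^{(j)}(r^2) \ = \ \int_0^\infty g_j(y)\,y^{m-1}\,k_r(y)\,dy\,,
\]
where $k_r(y):=y^{-m}K(y/r)$. The function $k_r$ is positive and non-increasing, and it equals $r^{-m}$ on $(0,r]$. By \eqref{eq:mellin} and Lemmas~\ref{lem:positive} and~\ref{lem:error}, for large $n$ and \emph{every} $r>0$,
\begin{align*}
\Phi_j(r) \ \ &\ge \ \ k_r(R_1)\Big(\int_0^{R_1}g_j(y)\,y^{m-1}dy-E_j\Big)\\
&\ge \ \ k_r(R_1)\big(P_j(m)M(m)-2E_j\big) \ \ > \ \ 0\,.
\end{align*}
If $r\ge R_1$, then also
\[
\big|\Phi_j(r)-P_j(m)M(m)\,r^{-m}\big| \ \ \le \ \ E_j\,r^{-m}.
\]
Next, $g(0)=\widehat g(0)=nV_nM(n)$, so
\[
0 \ < \ \Phi(0) \ = \ \Big(\frac1m+\frac1{\delta n}\Big)g(0) \ \le \ \frac2\delta\,V_nM(n)\,.
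\]
Set $\phi:=\Phi/\Phi(0)$ and $A:=M(m)/\Phi(0)$. Since $R_1\le R$, all the claims now follow except the lower bound on $A$. The convexity of $L$ gives $M(m)\ge r(n)^{\delta n}M(n)$. By \eqref{eq:radii}, for large $n$ we get $AV_n\ge\frac\delta2\,r(n)^{\delta n}\ge(\sqrt n/4)^{\delta n}$.
\end{proof}

\section{Transference bounds and kissing numbers}

Throughout this section we fix $\eta\in(0,\frac14)$, take $f$ from Theorem~\ref{thm:function}, and put
\[
R' \ := \ (1+\eta)R \ < \ \sqrt n\qquad\text{and}\qquad\nu \ := \ 2(1+\eta)^{-\delta n}.
\]
Thus $\nu$ is exponentially small in $n$. For a lattice $\L$ we write $S(\L):=\sum_{\l\in\L}f(\l)$. By \eqref{eq:psf} we have $S(\L^*)=|\L|\,S(\L)$. By \eqref{eq:tail}, the points of length at least $R'$ in any translate of $\L$ have total mass at most $\nu S(\L)$.

\subsection{The Euclidean transference bounds}

The proof of the next theorem follows the pattern of \cite{Banaszczyk}. For the successive minima, Banaszczyk differentiates the Gaussian explicitly. We use the convexity of $\phi$ instead.

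\begin{thm}[$\ell_2$ transference bounds]\label{thm:transference}
For every lattice $\L\subset\R^n$ and every $1\le i\le n$,
\[
\sigma_2(\L)\,\rho_2(\L^*) \ \le \ \Big(\frac1{\pi^2}+o(1)\Big)n
\quad\text{and}\quad
\sigma_2^{(i)}(\L)\,\sigma_2^{(n+1-i)}(\L^*) \ \le \ \Big(\frac1{\pi^2}+o(1)\Big)n\,,
\]
where the $o(1)$ terms depend only on $n$. Consequently $\sigma_1(\L)\rho_1(\L^*)\le(1/\pi^2+o(1))n^2$.
\end{thm}

\begin{proof}
Since $\eta$ is arbitrary, it suffices to bound both Euclidean products by $R'^2$ for large $n$. Both are invariant under scaling $\L$.

For the first, scale so that $\sigma_2(\L)=R'$. The non-zero vectors of $\L$ then have mass at most $\nu S(\L)$. For any $v\in\R^n$, \eqref{eq:psf} gives
\[
\sum_{y\in\L^*}f(y+v) \ \ \ge \ \ |\L|\Big(S(\L)-2\sum_{\l\in\L_{\ne0}}f(\l)\Big) \ \ \ge \ \ (1-2\nu)\,S(\L^*)\,.
\]
The terms with $\|y+v\|_2\ge R'$ contribute at most $\nu S(\L^*)$. Once $3\nu<1$, some $y\in\L^*$ must have $\|y+v\|_2<R'$. Hence $\rho_2(\L^*)\le R'$.

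Now suppose that the second product exceeds $R'^2$, and scale so that each factor exceeds $R'$. The vectors of length at most $R'$ in $\L$ and in $\L^*$ together span a space of dimension at most $(i-1)+(n-i)<n$. Let $\xi$ be a unit vector orthogonal to all of them. The Fourier transform of $4\pi^2(\xi\cdot x)^2f(x)$ is $-\partial_\xi^2f$. By Part~\ref{it:tail} of Theorem~\ref{thm:function}, both functions decay fast enough for \eqref{eq:psf}. Therefore
\begin{equation}\label{eq:second}
4\pi^2\sum_{\l\in\L}(\xi\cdot\l)^2f(\l) \ \ = \ \ \frac1{|\L|}\sum_{y\in\L^*}\Big(-2\phi'(\|y\|_2^2)-4(\xi\cdot y)^2\phi''(\|y\|_2^2)\Big).
\end{equation}

Only vectors longer than $R'$ contribute to the left-hand side. Let $T(r)$ be the mass of the vectors of $\L$ longer than $r$, so that $T(r)\le\nu(R'/r)^{\delta n}S(\L)$ for $r\ge R'$. The left-hand side is then at most
\[
4\pi^2\Big(R'^2\,T(R')+\int_{R'}^\infty2r\,T(r)\,dr\Big) \ \ \le \ \ 8\pi^2\nu R'^2S(\L)\,.
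\]

We turn to the right-hand side. For large $n$, Part~\ref{it:tail} gives $\phi(R'^2)\le R'^2|\phi'(R'^2)|$. For $0\le z\le R'^2$, convexity then gives
\[
\phi(z) \ \ \le \ \ \phi(R'^2)+R'^2|\phi'(z)| \ \ \le \ \ 2R'^2|\phi'(z)|\,.
\]
If $\|y\|_2\le R'$ then $\xi\cdot y=0$, so the term indexed by $y$ is at least $f(y)/R'^2$. If $\|y\|_2>R'$, then by Part~\ref{it:tail} the term is at least
\[
-4\|y\|_2^2\,\phi''(\|y\|_2^2) \ \ \ge \ \ -2m^2f(y)/R'^2.
\]
The right-hand side of \eqref{eq:second} is thus at least $(1-\nu-2m^2\nu)\,S(\L)/R'^2$. We conclude that $1\le\nu(1+2m^2+8\pi^2R'^4)$, which is false for large $n$.

The $\ell_1$ bound follows from $\|x\|_1\le\sqrt n\,\|x\|_2$.
\end{proof}

\subsection{No test function does better}

Let $F$ and $G$ be real, even, continuous functions on $\R^n$ such that $F$, $G$, $\widehat F$, and $\widehat G$ are integrable. We call $(F,G)$ a \emph{Poisson certificate} for the radii $(r,r')$ if
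\begin{equation}\label{eq:certificate}
\begin{aligned}
\text{(i)}\ &\ G\ge0\text{ everywhere},\\
\text{(ii)}\ &\ \widehat G(x)+|\widehat F(x)|\le0\text{ for }\|x\|_2>r\,,\\
\text{(iii)}\ &\ F(x)\le0\text{ for }\|x\|_2>r',\text{ and}\\
\text{(iv)}\ &\ \widehat F(0)>\widehat G(0)\,.
\end{aligned}
\end{equation}
Whenever Poisson summation is valid for these functions, a certificate proves that $\sigma_2(\L)\rho_2(\L^*)\le rr'$. Indeed, suppose that $\sigma_2(\L)>r$. Then (i), (ii), and (iv) give $\sum_{\l\in\L_{\ne0}}|\widehat F(\l)|\le\widehat G(0)<\widehat F(0)$. So $\sum_{y\in\L^*}F(y+v)>0$ for all $v$, and (iii) shows that $\rho_2(\L^*)\le r'$.

Every use of the generalized transference bound of \cite[Section 2]{MS} with Euclidean balls produces a certificate. Its hypotheses supply positive integrable functions $k$ and $\widehat k$ that are non-increasing on rays, numbers $u,u'\in(0,1]$, and $\alpha,\alpha'>0$ with $2\alpha+\alpha'<1$, such that
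\[
k(x)\le\alpha u^nk(ux)\ \text{ for }\|x\|_2>r\,,\qquad
\widehat k(x)\le\alpha'u'^n\,\widehat k(u'x)\ \text{ for }\|x\|_2>r'.
\]
Take
\[
F(x) \ := \ \widehat k(x)-\alpha'u'^n\,\widehat k(u'x)\qquad\text{and}\qquad G(x) \ := \ \frac\alpha{1-\alpha}\big(\widehat k(x)-\widehat k(x/u)\big)\,.
\]
Conditions (i) and (iii) are immediate. Condition (ii) holds because $0\le\widehat F\le k$ everywhere and $\widehat G(x)\le-k(x)$ for $\|x\|_2>r$. Finally, $\widehat G(0)\le2\alpha k(0)<(1-\alpha')k(0)=\widehat F(0)$. In particular, the choice $k=f$, $u=u'=1/(1+\eta)$, and $\alpha=\alpha'=\nu$ gives a certificate for $(R',R')$.

\begin{thm}[Limit of the method]\label{thm:optimal}
The infimum of $rr'$ over all Poisson certificates on $\R^n$ is $(1/\pi^2+o(1))n$.
\end{thm}

\begin{proof}
We have just proved the upper bound. Fix $0<c<1/\pi$, and suppose that there is a certificate with $rr'\le c^2n$. Dilating $F$ and $G$ by a common factor, and then enlarging the radii, we may assume that $r=r'=c\sqrt n$. Averaging over rotations preserves \eqref{eq:certificate}, so we may also assume that $F$ and $G$ are radial.

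Let $B$ be the ball of radius $c\sqrt n$, and put $Q:=\|F\|_{L^1}+\|\widehat F\|_{L^1}$. For large $n$, Theorem~\ref{thm:uncertainty} in the appendix gives
\[
\int_B|k| \ \ \le \ \ \tfrac18\big(\|k\|_{L^1}+\|\widehat k\|_{L^1}\big)\qquad\text{for }k=F,\ \widehat F,\ \widehat G\,.
\]
By (i) and (iv) we have $\|G\|_{L^1}=\widehat G(0)<\widehat F(0)\le Q$, and in particular $Q>0$. Each of $F$ and $\widehat G$ has non-negative integral and is non-positive outside $B$. So each has at least half of its $L^1$ norm in $B$. This gives
\[
\|F\|_{L^1} \ \le \ Q/4\qquad\text{and}\qquad\|\widehat G\|_{L^1} \ \le \ \tfrac14\big(\|\widehat G\|_{L^1}+Q\big)\,,
\]
and the second inequality says that $\|\widehat G\|_{L^1}\le Q/3$. By (ii), $\|\widehat F\|_{L^1}\le Q/8+\|\widehat G\|_{L^1}$. Adding these bounds gives $Q\le(\frac14+\frac18+\frac13)Q$, a contradiction.
\end{proof}

\subsection{The Euclidean kissing number}

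Following \cite{MS}, we call the number of non-zero lattice vectors of length at most $u$ times the minimum the \emph{$u$-handshake number}. The case $u=1$ is the kissing number. Our bound also applies to balls that are not centered at the origin.

\begin{thm}[$\ell_2$ handshake number bound]\label{thm:kissing}
For every lattice $\L\subset\R^n$, every $v\in\R^n$, and every $u\ge1$,
\[
\#\{\l\in\L \ : \ \|\l+v\|_2\le u\,\sigma_2(\L)\} \ \ \le \ \ \big((\sqrt{2e/\pi}+o(1))\,u\big)^n,
\]
where the $o(1)$ term depends only on $n$.
\end{thm}

\begin{proof}
Scale so that $\sigma_2(\L)=R'$, and let $N(u)$ be the maximum of the left-hand side over $v$. We have $S(\L)\le1+\nu S(\L)$, so $S(\L)\le2$ for large $n$. The first inequality in \eqref{eq:tail} and the monotonicity of $f$ give $N(u)\,\phi(u^2R'^2)\le2$. Now use Part~\ref{it:tail} of Theorem~\ref{thm:function}, together with $R'<\sqrt n$ and $V_n\le(2\pi e/n)^{n/2}$:
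\[
N(u) \ \ \le \ \ \frac{4(uR')^m}A \ \ \le \ \ 4V_n(uR')^n(4u)^{\delta n} \ \ \le \ \ 4\big(\beta_\eta\,(4u)^\eta\,u\big)^n,
\]
where $\beta_\eta:=\sqrt{2\pi e}\,(1+\eta)(1/\pi+\eta)$.

We use this bound for $u\le1/\eta$. For larger $u$, integrate the number of lattice points in a ball of radius $R'$ as its center ranges over a ball of radius $(u+1)R'$. This shows that $N(u)\le(u+1)^nN(1)$. In both ranges,
\[
N(u) \ \ \le \ \ 4\big(\beta_\eta\,(4/\eta)^\eta\,(1+\eta)\,u\big)^n.
\]
As $\eta\to0$, the coefficient of $u$ tends to $\sqrt{2e/\pi}$.
\end{proof}

\subsection{Handshake numbers in \texorpdfstring{$\ell_p$}{l\_p} norms for small \texorpdfstring{$p$}{p}}

It is noted in \cite{MS} that units in number fields make the $\ell_p$ handshake number unbounded as $p\to0$. We show that the base of its exponential growth in $n$ is polynomial in $1/p$. The upper bound needs no Fourier analysis. The lower bound applies the observation of \cite{MS} along a class field tower.

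\begin{thm}[$\ell_p$ handshake numbers]\label{thm:smallp}
Write $N_p(\L,u):=\#\{\l\in\L_{\ne0}:\|\l\|_p\le u\,\sigma_p(\L)\}$.
\begin{enumerate}
\item For every lattice $\L\subset\R^n$, every $p>0$, and every $u\ge1$,
\[
N_p(\L,u) \ \ \le \ \ \big(e\,(1+1/p)\,\lceil2eu\rceil\big)^n.
\]
\item There is an absolute constant $c>0$ such that, for infinitely many $n$, some lattice $\L\subset\R^n$ satisfies
\[
N_p(\L,u) \ \ \ge \ \ \big(c\sqrt{(\log u)/p}\,\big)^{n-1}\qquad\text{for all }p>0\text{ and }u>1\,.
\]
\end{enumerate}
\end{thm}

\begin{proof}
For the first part, scale so that $\sigma_p(\L)^p=n$. To each vector $\l$ being counted, assign the non-negative integers $k_i:=\lfloor|\l_i/u|^p/p\rfloor$. Their sum is at most $n/p$, so the number of possible tuples $(k_i)$ is at most $\binom{n+\lfloor n/p\rfloor}n\le(e(1+1/p))^n$.

Fix such a tuple and put $b_i:=(p(k_i+1))^{1/p}$. The vectors assigned to it lie in the box $\prod_i[-ub_i,ub_i]$. Cut the $i$-th side of this box into $\lceil2eu\rceil$ intervals of length at most $b_i/e$. If $x$ is the difference of two points in one cell, then
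\[
\|x\|_p^p \ \le \ e^{-p}\sum_ib_i^p \ \le \ e^{-p}(1+p)\,n \ < \ n\,.
\]
So each cell holds at most one lattice point, and the first part follows.

For the second part, there are totally real number fields of arbitrarily large degree $n$ whose discriminants satisfy $D\le C_0^n$ for an absolute constant $C_0$ \cite{Martinet}. The residue at $1$ of the Dedekind zeta function is at most $(e\log D/(2n-2))^{n-1}$ \cite{Louboutin}. By the class number formula, the regulator is then at most $C_1^n$ for an absolute constant $C_1$. Let $\L\subset\R^n$ be the ring of integers, embedded by the $n$ real places. Every non-zero $\l\in\L$ has $\prod_i|\l_i|\ge1$, and $1\in\L$. The arithmetic--geometric mean inequality therefore gives $\sigma_p(\L)^p=n$.

As $\l$ ranges over the units, the vectors $(\log|\l_i|)_i$ form a lattice of covolume at most $\sqrt n\,C_1^n$ in the hyperplane $\sum_ix_i=0$. Put $T:=\sqrt{2(\log u)/p}$. The section of $[-T/2,T/2]^n$ by this hyperplane has volume at least $T^{n-1}$ \cite{Vaaler}. By averaging, some translate of the section contains at least $T^{n-1}/(\sqrt n\,C_1^n)$ points of that lattice. Subtracting one of these points from all of them, we obtain at least as many units with $|\log|\l_i||\le T$ for every $i$.

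For $|x|\le T$, convexity gives $e^{px}\le\cosh(pT)+(x/T)\sinh(pT)$. So each of these units satisfies
\[
\|\l\|_p^p \ \ \le \ \ n\cosh(pT) \ \ \le \ \ n\,e^{p^2T^2/2} \ \ = \ \ n\,u^p,
\]
and the second part follows.
\end{proof}

\appendix

\section{An \texorpdfstring{$L^1$}{L1} uncertainty principle}

Here we prove the estimate used in Theorem~\ref{thm:optimal}. For Fourier eigenfunctions that vanish at the origin it is due to \cite[Chapter 1]{OpenAI}. We follow the same method, with an extra factor that cancels the pole caused by the value at the origin.

\begin{thm}\label{thm:uncertainty}
For each $0<c<1/\pi$ there is a $c'>0$ such that the following holds for large $n$. If $k$ is a continuous radial function on $\R^n$ with $k,\widehat k\in L^1$, then
\[
\int_{\|x\|_2\le c\sqrt n}|k(x)|\,dx \ \ \le \ \ e^{-c'n}\big(\|k\|_{L^1}+\|\widehat k\|_{L^1}\big)\,.
\]
\end{thm}

\begin{proof}
Normalize so that $\|k\|_{L^1}+\|\widehat k\|_{L^1}=1$, and put $r:=c\sqrt n$. Both $k$ and $\widehat k$ are bounded. For $0<\Re s<n$,
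\begin{equation}\label{eq:Z}
Z(s) \ := \ r^s\int_{\R^n}k(x)\,\|x\|_2^{-s}dx \ = \ r^s\pi^{s-n/2}\,\frac{\Gamma((n-s)/2)}{\Gamma(s/2)}\int_{\R^n}\widehat k(y)\,\|y\|_2^{s-n}dy\,.
\end{equation}
This follows by integrating the identity $\int k(x)e^{-\pi t\|x\|_2^2}dx=t^{-n/2}\int\widehat k(y)e^{-\pi\|y\|_2^2/t}dy$ against $t^{s/2-1}dt$. The function
\[
Z_1(s) \ := \ \frac{n-s}{n+2-s}\,Z(s)
\]
is holomorphic in the strip, and extends to a bounded continuous function on its closure. To see this, use the first expression in \eqref{eq:Z} for $\Re s\le n/2$, and the second with Stirling's formula for $\Re s\ge n/2$.

On the line $\Re s=0$ we have $|Z_1|\le1$. On the line $s=n+2iy$,
\[
|Z_1(s)| \ \ \le \ \ (\pi r^2)^{n/2}\,\frac{|\Gamma(1+iy)|}{|1+iy|\,|\Gamma(n/2+iy)|}\,.
\]
Integrate the standard bound $|\psi(z)-\log z|\le1/\Re z$ from $1+iy$ to $n/2+iy$, and use $\log|1+iy|\ge\int_0^1\log|x+iy|\,dx$. With $y=n\xi/2$, this gives
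\[
\log|Z_1(n+in\xi)| \ \le \ \log\frac n2+\frac n2\,b(\xi)\,,\qquad b(\xi) \ := \ \log(2\pi c^2)-\int_0^1\log|x+i\xi|\,dx\,.
\]
We now apply the Poisson inequality for a strip \cite[Chapter V, Lemma 4.2]{SW}. For $0<\theta<1$ it gives
\begin{equation}\label{eq:strip}
\log|Z_1(\theta n+in\xi)| \ \le \ \log\frac n2+\frac n2\,(p_\theta*b)(\xi)\,,\qquad p_\theta(\xi) \ := \ \frac{\sin\pi\theta}{2(\cosh\pi\xi+\cos\pi\theta)}\,,
\end{equation}
where $p_\theta$ has total mass $\theta$. Both $p_\theta$ and $b$ are even and decreasing in $|\xi|$, so $p_\theta*b$ is largest at $0$.

As $\theta\to0$, the function $p_\theta/\theta$ tends to the probability density $p(\xi):=\frac\pi4\sech^2(\pi\xi/2)$, and it is $O(e^{-\pi|\xi|})$ uniformly. This density satisfies $\int p(\xi)\cos(\xi t)\,d\xi=t/\sinh t$. We also have $\log|x+i\xi|=\int_0^\infty(e^{-t}-e^{-xt}\cos\xi t)\,dt/t$ for $x>0$. Hence, by \eqref{eq:wallis},
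\begin{align*}
\int_\R p(\xi)\int_0^1\log|x+i\xi|\,dx\,d\xi \ \ &= \ \ \int_0^\infty\Big(e^{-t}-\frac{1-e^{-t}}{\sinh t}\Big)\frac{dt}t\\
&= \ \ -\int_0^\infty e^{-t}\tanh(t/2)\,\frac{dt}t \ \ = \ \ -\log\frac\pi2\,.
\end{align*}
Therefore $(p_\theta*b)(0)/\theta\to\log(\pi^2c^2)<0$.

Fix $\theta<\frac12$, depending only on $c$, for which $U:=p_\theta*b$ has a negative maximum. Since $b(\xi)\le O(1)-\log(1+|\xi|)$, we also have $U(\xi)\le O(1)-\theta\log(1+|\xi|)$. These two facts show that $\int_\R e^{nU(\xi)/2}d\xi$ is exponentially small in $n$. For $n\ge4$ we have $|Z|\le2|Z_1|$ on the line $\Re s=\theta n$. So \eqref{eq:strip} shows that
\[
I \ := \ \int_\R|Z(\theta n+i\tau)|\,d\tau \ \ \le \ \ n^2\int_\R e^{nU(\xi)/2}\,d\xi
\]
is exponentially small as well.

Finally, regard $k$ as a function of the radius, and put $\chi(t):=nV_n(re^t)^nk(re^t)$. Then $Z(s)=\int_\R\chi(t)e^{-st}dt$, and Fourier inversion gives $|\chi(t)|\le e^{\theta nt}I/(2\pi)$. We conclude that
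\[
\int_{\|x\|_2\le r}|k(x)|\,dx \ \ = \ \ \int_{-\infty}^0|\chi(t)|\,dt \ \ \le \ \ \frac I{2\pi\theta n}\,.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{AS} D.~Aggarwal and N.~Stephens-Davidowitz, \emph{An improved constant in Banaszczyk's transference theorem}, arXiv:1907.09020 (2019).

\bibitem{Banaszczyk} W.~Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

\bibitem{BHLS} H.~Bennett, M.~Hhan, Z.~Li, and N.~Stephens-Davidowitz, \emph{Lattices with large kissing number from local density}, arXiv:2610.14380 (2026).

\bibitem{CE} H.~Cohn and N.~Elkies, \emph{New upper bounds on sphere packings I}, Ann. of Math. \textbf{157} (2003), 689--714.

\bibitem{KL} G.~A.~Kabatiansky and V.~I.~Levenshtein, \emph{Bounds for packings on a sphere and in space}, Problems Inform. Transmission \textbf{14} (1978), 1--17.

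\bibitem{LK} T.~Laarhoven and S.~D.~Kominers, \emph{A lattice family with kissing numbers $\tau(\mathcal L_n)\ge e^{2\sqrt n}$}, arXiv:2609.13608 (2026).

\bibitem{Louboutin} S.~Louboutin, \emph{Explicit bounds for residues of Dedekind zeta functions, values of $L$-functions at $s=1$, and relative class numbers}, J. Number Theory \textbf{85} (2000), 263--282.

\bibitem{Martinet} J.~Martinet, \emph{Tours de corps de classes et estimations de discriminants}, Invent. Math. \textbf{44} (1978), 65--73.

\bibitem{MS} S.~D.~Miller and N.~Stephens-Davidowitz, \emph{Kissing numbers and transference theorems from generalized tail bounds}, SIAM J. Discrete Math. \textbf{33} (2019), 1313--1325; arXiv:1802.05708.

\bibitem{MH} J.~Milnor and D.~Husemoller, \emph{Symmetric Bilinear Forms}, Springer, 1973.

\bibitem{OpenAI} OpenAI, \emph{Ten advances in mathematics and theoretical computer science}, preprint (2026).

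\bibitem{SW} E.~M.~Stein and G.~Weiss, \emph{Introduction to Fourier Analysis on Euclidean Spaces}, Princeton University Press, 1971.

\bibitem{Vaaler} J.~D.~Vaaler, \emph{A geometric inequality with applications to linear forms}, Pacific J. Math. \textbf{83} (1979), 543--553.

\end{thebibliography}

\end{document}
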